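\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,tabularx}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\DeclareMathOperator{\mean}{mean}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator*{\argmin}{argmin}
\newcommand{\RR}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\title{\textbf{Geodesically Convex Optimization in Tree Space:\\
Exponential Lower Bounds and Polynomial-Time Means}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove two complementary results on geodesically convex optimization in CAT(0) cube complexes, a class that includes the Billera--Holmes--Vogtmann space of phylogenetic trees. First, no black-box method is polynomial in the dimension. On a product of $n$ stars with $k\ge3$ rays, constant relative accuracy requires $2^{\Omega(n)}$ queries, even for randomized algorithms that see the objective on an entire orthant at each query. An exponential bound also holds in tree space. The same construction shows that minimizing a $k$-submodular function takes exponentially many value queries for every $k\ge3$. This answers a question of Huber and Kolmogorov negatively, and we determine the base of the exponential to be $\Theta(\sqrt k)$. Second, the Fr\'echet mean of finitely many points in tree space, or in any finite CAT(0) cube complex, can be computed within distance $\eps$ in time polynomial in the input size and $\log(1/\eps)$. Medians, circumcenters and other convex monotone functions of the distances can be optimized in polynomial time as well. The main step is an exact convexification: the mean in tree space minimizes an explicit strongly convex function on a single Euclidean orthant.
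\end{abstract}
\noindent\textbf{Keywords:} geodesic convexity; oracle complexity; Fr\'echet mean; tree space; $k$-submodular functions.

\section{Introduction}\label{sec:intro}

Let $f$ be an $L$-Lipschitz geodesically convex function on a Hadamard space $X$, with a minimizer within distance $R$ of a known point. We want a point $\widehat x$ with
\begin{equation}\label{eq:target}
 f(\widehat x)-\min f\le\eps LR ,
\end{equation}
and we ask how much nonpositive curvature adds to the cost of finding it.

On a manifold of curvature at least $-1$, the known bounds involve $\zeta=R/\tanh R$. Subgradient descent uses $O(\zeta\eps^{-2})$ queries~\cite{ZS16}. Wu et al.~\cite{Wu26} and Criscitiello~\cite{C26} recently proved that this is optimal in hyperbolic space, as conjectured in~\cite{CB23}. A number of queries polynomial in $\zeta$, the dimension and $\log(1/\eps)$ also suffices~\cite{Rus}. In that setting curvature costs only a polynomial factor.

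These guarantees say nothing once geodesics branch, because the curvature then has no lower bound. Branching is the large-scale form of hyperbolicity: a rescaled hyperbolic plane looks like a tree. It also occurs in a principal application of the subject, averaging phylogenetic trees in the space of Billera, Holmes and Vogtmann~\cite{BHV}. That space consists of exponentially many Euclidean orthants. Convex optimization is easy on each of them, and the difficulty is to find the right one. Two questions arise. Is there a general method, like the ellipsoid method, whose cost is polynomial in the dimension? If not, can the mean of a set of trees still be computed in polynomial time?

\paragraph{Our contribution.}
We answer both questions. Theorem~\ref{thm:lower} shows that black-box optimization needs exponentially many queries on products of tripods and in tree space. Theorem~\ref{thm:ksub} gives the discrete form of this result, which settles the oracle problem for $k$-submodular functions posed in~\cite{HK12}. The hard objective adapts the convex-carrier construction of~\cite{Wu26}.

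Theorem~\ref{thm:mean} gives a polynomial-time algorithm for means in tree space and in every finite CAT(0) cube complex. To our knowledge, no earlier algorithm for means of trees is polynomial in both the input size and $\log(1/\eps)$. We extend the Fr\'echet function to weighted collections of splits that need not form a tree. The extension is convex in the ordinary sense, and its minimizer is always a tree.

\begin{table}[t]
\caption{Bounds with and without a lower bound on curvature. Polynomial factors in the input size are suppressed in the last two rows.}
\label{tab:comparison}
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabularx}{\textwidth}{@{}llX@{}}
\toprule
\textbf{Work} & \textbf{Complexity} & \textbf{Setting}\\
\midrule
\multicolumn{3}{@{}l}{\textbf{Black-box objectives (queries)}}\\
\cite{ZS16,Wu26,C26} & $\Theta(\zeta\eps^{-2})$ & Hyperbolic space, high dimension\\
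\cite{Rus} & $\poly(n,\zeta,\log(1/\eps))$ & Hadamard $n$-manifolds, curvature $\ge-1$\\
\textbf{Theorem~\ref{thm:lower}} & $2^{\Omega(n)}$ & $n$ tripods; trees with $3n+1$ leaves\\
\textbf{Theorem~\ref{thm:ksub}} & $(\Theta(\sqrt k))^{n}$ & $k$-submodular functions, $k\ge3$, large $n$\\
\midrule
\multicolumn{3}{@{}l}{\textbf{Means and medians (time)}}\\
\cite{GLLN26} & $\poly(1/\eps)$ & Hadamard spaces with computable rays\\
\textbf{Theorem~\ref{thm:mean}} & $\poly(\log(1/\eps))$ & Tree space; CAT(0) cube complexes\\
\bottomrule
\end{tabularx}
\end{table}

\paragraph{Dimension and scope.}
Table~\ref{tab:comparison} collects the bounds. The lower bounds are unconditional and allow randomization. The algorithm for means is deterministic and runs in the Turing model. Its input lists the splits of the given trees, or the hyperplanes of the complex, and never the exponentially many cells.

\paragraph{Organization.}
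Section~\ref{sec:related} reviews earlier work, Section~\ref{sec:model} states the results, and Section~\ref{sec:overview} outlines the proofs. Section~\ref{sec:schedules} describes geodesics by schedules. Section~\ref{sec:lower} proves the lower bounds and Section~\ref{sec:mean} gives the algorithm for means. Section~\ref{sec:upper} contains the upper bound for $k$-submodular functions.

\section{Related Work}\label{sec:related}

\paragraph{Curvature lower bounds.}
Hamilton and Moitra~\cite{HM21} and Criscitiello and Boumal~\cite{CB22,CB23} showed that negative curvature increases oracle complexity. The sharp bound of Wu et al.~\cite{Wu26} uses functions $y\mapsto\min_{x\in K}\{\mu\,d(x,p)+d(y,x)\}$ with a convex carrier $K$. A query reveals little when its minimizing contact in $K$ is already public. We borrow this device, with a segment as carrier and the $\ell_1$ distance in place of $d$. Criscitiello, Mart\'inez-Rubio and Boumal~\cite{CMRB23} asked for a polynomial, linearly convergent method on manifolds. Our results address the analogous question in singular spaces.

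\paragraph{Geodesics in cube complexes.}
Owen and Provan~\cite{OP11} computed geodesics in tree space in polynomial time through bipartite vertex covers. Miller, Owen and Provan~\cite{MOP15} extended this to orthant spaces. Ardila, Owen and Sullivant~\cite{AOS12} gave a compact encoding of CAT(0) cube complexes. Hayashi~\cite{Hay21} computed geodesics in that encoding in polynomial time by repeated local steps in orthant spaces. Section~\ref{sec:schedules} recasts these geodesic results in the form we need. Our passage from orthant spaces to complexes follows Hayashi's local-to-global idea.

\paragraph{Means in Hadamard spaces.}
Means of trees are usually approximated by Sturm's iteration~\cite{Stu03,MOP15} or by proximal splitting~\cite{Bac14}. Goodwin, Lewis, L\'opez-Acedo and Nicolae~\cite{GLLN26} obtain bounds polynomial in $1/\eps$ from Busemann subgradients, and Hirai~\cite{Hir26} applies their method to Euclidean buildings. Faster methods work within one cell at a time~\cite{SPM18,GLLN25}, without a polynomial bound on the cost of finding the optimal cell. Our convexification uses the bipartite double cover of a graph, which Nemhauser and Trotter~\cite{NT75} used for the vertex cover relaxation.

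\paragraph{Discrete convexity.}
The cases $k=1$ and $k=2$ of $k$-submodular minimization are submodular and bisubmodular minimization, and both are polynomial in the oracle model~\cite{Sch00,FI05}. For general $k$, Huber and Kolmogorov~\cite{HK12} proved a min--max theorem and left the oracle problem open. Sums of explicitly tabulated terms can be minimized by linear programming~\cite{KTZ15}. Hiding a planted solution behind a concentration inequality is a standard technique for submodular lower bounds; see, for example,~\cite{SF11}.

\section{Oracle Model and Main Results}\label{sec:model}

\subsection{Orthant spaces and cube complexes}

For a finite graph $G=(V,E)$, the \emph{orthant space} is
\[
 \OO(G)=\{x\in\RR_+^V:\ x_ux_v=0\text{ for all }uv\in E\}.
\]
It is a union of orthants, one for each stable set of $G$. We give it the length metric $d$ induced by the Euclidean norm $\norm\cdot$. It is a Hadamard space for every $G$, by Gromov's link condition~\cite{BH99,MOP15}. Two cases are central.
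\begin{itemize}
\item If $G$ consists of $n$ disjoint cliques of size $k$, then $\OO(G)$ is the product $S_k^n$ of $n$ stars with $k$ rays each. Thus $S_2^n=\RR^n$.
\item Let $V$ be the set of splits of $\ell$ leaves into two parts of size at least two. Join two splits if they are incompatible, that is, if all four intersections of their parts are nonempty. Then $\OO(G)$ is the tree space $\mathcal T_\ell$, of dimension $\ell-3$. Lengths of pendant edges, if wanted, are additional isolated vertices.
\end{itemize}

A \emph{literal} of a coordinate $e$ on $[0,1]^N$ is one of the functions $x_e$ and $1-x_e$. A \emph{conflict} is a pair of literals of different coordinates. Every finite CAT(0) cube complex with $N$ hyperplanes has the form
\[
 X=\{x\in[0,1]^N:\ h(x)h'(x)=0\text{ for every conflict }\{h,h'\}\text{ in a given list}\},
\]
again with the induced length metric~\cite{AOS12}. A CAT(0) complex given as input is presented by such a list. In an orthant space we call the pairs $\{x_u,x_v\}$, $uv\in E$, its conflicts.

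Write $x\#_\lambda t$ for the point at fraction $\lambda$ of the geodesic from $x$ to $t$. For weights $w_i\ge0$ with sum one, $\mean_w(t^1,\dots,t^m)$ is the unique minimizer of the Fr\'echet function $\sum_iw_id(\cdot,t^i)^2$. We use standard properties of Hadamard spaces~\cite{BH99,Stu03}. The metric is jointly convex, and projection onto a closed convex set does not increase distances. Moreover, with $y=\mean_w(t^1,\dots,t^m)$,
\begin{align}
 d(z,x\#_\lambda t)^2&\le(1-\lambda)d(z,x)^2+\lambda d(z,t)^2-\lambda(1-\lambda)d(x,t)^2,\label{eq:cat}\\
 \textstyle\sum_iw_id(z,t^i)^2&\ge\textstyle\sum_iw_id(y,t^i)^2+d(z,y)^2,\label{eq:variance}\\
 d\bigl(y,\mean_w(p^1,\dots,p^m)\bigr)&\le\textstyle\sum_iw_id(t^i,p^i).\label{eq:contract}
\end{align}

\subsection{Exponential query complexity}

An \emph{orthant query} names a stable set of $G$ and receives the entire restriction of $f$ to the corresponding closed orthant. It therefore supplies values, subgradients relative to that orthant, and the exact minimum over it.

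Let $Q(X,\eps)$ be the least number of orthant queries with which a randomized algorithm attains \eqref{eq:target} with probability at least $1/2$. The guarantee must hold for every $L$-Lipschitz geodesically convex $f$ with a minimizer within distance $R$ of the origin. The output need not have been queried. By scaling, $Q$ does not depend on $L$ or $R$. Put
\[
 \mathrm{KL}(a\Vert b)=a\log\frac ab+(1-a)\log\frac{1-a}{1-b}.
\]

\begin{theorem}[Black-box lower bound]\label{thm:lower}
For $n\ge1$, $k\ge3$ and $0<\eps<1-2/k$,
\[
 \boxed{\quad Q(S_k^n,\eps)\ \ge\ \tfrac12\exp\Bigl(n\,\mathrm{KL}\bigl(\tfrac{1-\eps}2\big\Vert\tfrac1k\bigr)\Bigr)-1.\quad}
\]
In tree space, $Q\bigl(\mathcal T_{3n+1},\tfrac1{11n}\bigr)\ge\tfrac12e^{n/72}-1$.
\end{theorem}

For $x,y\in\{0,1,\dots,k\}^n$, define $x\sqcap y$ and $x\sqcup y$ coordinatewise as follows. If $x_i$ and $y_i$ are distinct and nonzero, both are $0$. Otherwise they are $\min(x_i,y_i)$ and $\max(x_i,y_i)$, respectively. A function $g$ is \emph{$k$-submodular} if
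\[
 g(x)+g(y)\ge g(x\sqcap y)+g(x\sqcup y)\qquad\text{for all }x,y.
\]
Let $Q_{\rm sub}(n,k)$ be the number of value queries needed to find a minimizer with probability at least $1/2$.

\begin{theorem}[$k$-submodular minimization]\label{thm:ksub}
For every $k\ge3$,
\[
 \frac12\left(\frac{k}{2\sqrt{k-1}}\right)^{n}-1\ \le\ Q_{\rm sub}(n,k)\ \le\ \poly(n,\log k)\,2^nk^{\lceil n/2\rceil}.
\]
The lower bound holds for functions with values in $\{-1,0,\dots,n\}$. The upper bound is attained deterministically.
\end{theorem}

The base in the lower bound exceeds one for every $k\ge3$, and it is at least $\sqrt k/2$.

\subsection{Polynomial-time means}

\begin{theorem}[Means and other centers]\label{thm:mean}
Let $X$ be tree space, an orthant space given by its graph, or a finite CAT(0) cube complex given by its conflicts. Let $t^1,\dots,t^m\in X$ be rational points and let $\eps>0$. The following can be computed deterministically in time polynomial in the input size and $\log(1/\eps)$.
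\begin{enumerate}
\item For rational weights $w$, a point of $X$ within distance $\eps$ of $\mean_w(t^1,\dots,t^m)$.
\item A point of $X$ minimizing $\Phi\bigl(d(\cdot,t^1),\dots,d(\cdot,t^m)\bigr)$ up to additive error $\eps$. Here $\Phi:\RR_+^m\to\RR$ is convex, nondecreasing in each argument, $\Lambda$-Lipschitz in the maximum norm for a given $\Lambda$, and computable to $b$ bits in time polynomial in $b$ and the size of its argument.
\end{enumerate}
\end{theorem}

A weighted sum for $\Phi$ gives the geometric median, and the maximum gives the circumcenter. We use the ellipsoid method in the following standard form. It follows by applying~\cite[Section~4.3]{GLS88} to a truncated epigraph.

\begin{fact}\label{fact:ellipsoid}
Let $P$ be a nonempty rational polytope given by inequalities. Let $F:P\to\RR$ be convex, $\Lambda$-Lipschitz, and computable to $b$ bits in time polynomial in $b$ and the size of its argument. A rational $x\in P$ with $F(x)\le\min F+\eta$ can be found in time polynomial in the input size, $\log\Lambda$ and $\log(1/\eta)$.
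\end{fact}

\section{Proof Overview}\label{sec:overview}

\paragraph{A third ray hides the descent direction.}
Choose a secret ray $\sigma_i$ in each star, and let the carrier be the segment that advances along all secret rays together. Moving the contact along this segment reduces its $\ell_1$ distance from a query in the stars where the query uses the secret ray. It increases the distance in the other stars. The contact therefore stays at the origin unless nearly half of the query's rays are correct, and then the reply does not depend on $\sigma$. With two rays, a random guess gets half of them right. With three rays it gets a third.

\paragraph{Incompatibility is a convex penalty.}
In an orthant space we write
\[
 d(x,t)^2=\norm{x-t}^2+\Gamma(x,t),
\]
where $\Gamma$ charges for coordinates that must wait for one another. The penalty is defined for all $x\in\RR_+^V$ and is convex in $x$. Dropping the constraints $x_ux_v=0$ thus turns the mean problem into a Euclidean convex program.

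\paragraph{The double cover repairs every infeasible point.}
Any $x\in\RR_+^V$ becomes feasible when placed on one side of the bipartite double cover of $G$. The midpoint of its two placements is symmetric, so it comes from a point of $\OO(G)$. Inequality \eqref{eq:cat} shows that this point is at least as good as $x$ for every data point. Hence the relaxation is exact.

\paragraph{Local means give global means.}
A small ball in a CAT(0) cube complex lies in an orthant space. We move a short way from the current point toward each data point and take the mean of the resulting nearby points. This map is a contraction whose fixed point is the required mean.

\section{Schedules and Exact Distances}\label{sec:schedules}

Let $X$ be an orthant space or a finite CAT(0) cube complex. Fix $x,t\in X$ and put $M=\{e:x_e\ne t_e\}$. Write $e\to f$ if there is a conflict between a literal $h$ of $e$ and a literal $h'$ of $f$ with $h(x)>0$ and $h'(t)>0$. In that case $h(t)=h'(x)=0$, so $e,f\in M$.

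A \emph{schedule} assigns times $0\le\alpha_e<\beta_e\le1$ to each $e\in M$, with $\beta_e\le\alpha_f$ whenever $e\to f$. Its \emph{path} moves coordinate $e$ linearly from $x_e$ to $t_e$ during $[\alpha_e,\beta_e]$ and keeps it constant at other times. The energy $\int_0^1\norm{\gamma'}^2$ of this path $\gamma$ is
\[
 \mathcal E=\sum_{e\in M}\frac{(x_e-t_e)^2}{\beta_e-\alpha_e}.
\]

\begin{lemma}[Geodesics are optimal schedules]\label{lem:schedule}
The path of every schedule lies in $X$. The least energy is $d(x,t)^2$, and the geodesic is the path of a schedule of least energy.
\end{lemma}
\begin{proof}
Consider a conflict $\{h,h'\}$. If one literal vanishes at both $x$ and $t$, it vanishes along the path. Otherwise we may name them so that $h(x)>0$ and $h'(t)>0$, giving an arrow $e\to f$. Then $h$ vanishes from time $\beta_e$ on and $h'$ vanishes up to time $\alpha_f\ge\beta_e$. So the path lies in $X$, and $\mathcal E\ge d(x,t)^2$.

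Let $\gamma$ be the constant-speed geodesic. For $e\in M$, let $\alpha_e$ be the last time with $\gamma_e=x_e$, and let $\beta_e$ be the first later time with $\gamma_e=t_e$. Suppose $e\to f$ through $\{h,h'\}$. Then $h'(\gamma)>0$ on $(\alpha_f,1]$, so $h(\gamma)=0=h(t)$ on $[\alpha_f,1]$. Hence $\alpha_e<\alpha_f$ and $\beta_e\le\alpha_f$, and we have a schedule. By Cauchy--Schwarz its energy is at most $\int_0^1\norm{\gamma'}^2=d(x,t)^2$. A path with this energy is a constant-speed geodesic, so it equals $\gamma$.
\end{proof}

Coordinates are thus monotone along geodesics, and the intersection of $X$ with a coordinate box is convex. Since a schedule exists, the relation $\to$ is acyclic. Moving one coordinate at a time in a topological order gives a \emph{sequential} schedule with intervals of length $1/|M|$. In particular $d(x,t)\le\norm{x-t}_1$.

\begin{lemma}[Computing geodesics]\label{lem:compute}
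For rational $x,t,\lambda$, one can compute $d(x,t)^2$ up to $\eta^2$, and a rational point of $X$ within distance $\eta$ of $x\#_\lambda t$, in time polynomial in the input size and $\log(1/\eta)$.
\end{lemma}
\begin{proof}
Average an optimal schedule and a sequential one with weights $1-\theta$ and $\theta$. The result has intervals of length at least $\theta/|M|$ and energy at most $d(x,t)^2/(1-\theta)$. Schedules with this lower bound on the lengths form a polytope. On it $\mathcal E$ is convex, with Lipschitz constant $O(\norm{x-t}_1^2|M|^2/\theta^2)$. For small $\theta$, Fact~\ref{fact:ellipsoid} gives a schedule with $\mathcal E\le d(x,t)^2+\eta^2$.

Let $p$ be its point at time $\lambda$, and let $\mathcal E_1,\mathcal E_2$ be the energies spent before and after. Then $d(p,x)^2\le\lambda\mathcal E_1$ and $d(p,t)^2\le(1-\lambda)\mathcal E_2$. By \eqref{eq:cat},
\[
 d(p,x\#_\lambda t)^2\le\lambda(1-\lambda)\bigl(\mathcal E-d(x,t)^2\bigr)\le\eta^2.\qedhere
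\]
\end{proof}

For the rest of this section let $X=\OO(G)$. An arrow $u\to v$ is now an edge with $x_u>0$ and $t_v>0$. We call $u$ a \emph{tail} and $v$ a \emph{head}. A tail has $t_u=0$, so no coordinate is both. Lengthening an interval lowers the energy. In an optimal schedule, therefore, tails move on $[0,\beta_u]$, heads move on $[\alpha_v,1]$, and all other coordinates are affine on $[0,1]$.

For \emph{arbitrary} $x,t\in\RR_+^V$, define
\begin{equation}\label{eq:Gamma}
 \Gamma(x,t)=\inf\Bigl\{\sum_{e\in V}\bigl(r_ex_e^2+s_et_e^2\bigr):\ r,s\in(0,\infty)^V,\ \ r_us_v\ge1\text{ for all }uv\in E\Bigr\},
\end{equation}
where each edge is taken in both orders.

\begin{lemma}[The incompatibility penalty]\label{lem:Gamma}
The function $\Gamma$ is symmetric. In each argument it is nondecreasing, positively homogeneous of degree one, and convex. The map $\Gamma(\cdot,t)$ is $2\norm t$-Lipschitz. For $x,t\in\OO(G)$,
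\begin{equation}\label{eq:distance}
 d(x,t)^2=\norm{x-t}^2+\Gamma(x,t).
\end{equation}
\end{lemma}
\begin{proof}
Symmetry and monotonicity are clear. Replacing $(r,s)$ by $(r/c,cs)$ gives $\Gamma(cx,t)=c\,\Gamma(x,t)$ for $c>0$. Put $q_e=1/r_e$. The objective $\sum_e(x_e^2/q_e+s_et_e^2)$ is jointly convex in $(x,q,s)$, and the constraints $q_u\le s_v$ are linear. So $\Gamma(\cdot,t)$ is convex, hence subadditive. Constant $r$ and $s$ give $\Gamma(x,t)\le2\norm x\norm t$. With monotonicity and subadditivity this proves the Lipschitz bound.

If $x_u=0$ or $t_v=0$, the constraint $r_us_v\ge1$ can be met at no cost by increasing $r_u$ or $s_v$. Only the constraints on arrows remain, and a variable in none of them can tend to zero. For tails and heads put $\beta_u=1/(1+r_u)$ and $1-\alpha_v=1/(1+s_v)$. Then $\beta_u\le\alpha_v$ is equivalent to $r_us_v\ge1$. Since $t_u=0$ for tails and $x_v=0$ for heads, the energy is
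\[
 \norm{x-t}^2+\sum_{\text{tails }u}r_ux_u^2+\sum_{\text{heads }v}s_vt_v^2 .
\]
Lemma~\ref{lem:schedule} now gives \eqref{eq:distance}.
\end{proof}

\begin{lemma}[Two convex functions]\label{lem:convex}
For every $v\in V$, the functions $x\mapsto x_v$ and $h_v(x)=\sum_{u:\,uv\in E}x_u-x_v$ are geodesically convex on $\OO(G)$.
\end{lemma}
\begin{proof}
The form of an optimal schedule shows that each coordinate is convex in time. If $v$ is neither a head nor a tail, its coordinate is affine, so $h_v$ is convex along the geodesic. Otherwise, after reversing time if necessary, $v$ is a head.

Let $c_e$ be the speed of coordinate $e$ while it moves. Let $U$ be the set of tails $u\to v$ with $\beta_u=\alpha_v$. The only time at which the slope of $h_v$ could decrease is $\alpha_v$, where it changes by $\sum_{u\in U}c_u-c_v$. Decrease $\alpha_v$ and all $\beta_u$, $u\in U$, by the same small amount. The schedule stays feasible, and its energy changes at rate $\sum_{u\in U}c_u^2-c_v^2$. This rate is nonnegative by optimality. Hence $\sum_{u\in U}c_u\ge c_v$.
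\end{proof}

\section{A Hidden Carrier for Arbitrary Queries}\label{sec:lower}

\subsection{The hard objective}

Suppose $G$ contains disjoint cliques $C_1,\dots,C_n$ of size $k$ with no edges between different cliques. Let $W$ be the set of remaining vertices and put $\omega(x)=\sum_{e\in W}x_e$. Fix $0<\mu<1$. For $\sigma\in C_1\times\dots\times C_n$, define
\begin{equation}\label{eq:hard}
 F_\sigma(x)=\min_{0\le\lambda\le1}\Bigl\{\sum_{i=1}^n\Bigl(|x_{\sigma_i}-\lambda|+\sum_{v\in C_i\setminus\{\sigma_i\}}x_v+\omega(x)\Bigr)-\mu n\lambda\Bigr\}.
\end{equation}
The expression in braces at $\lambda=0$ is the public function
\[
 F_0(x)=\sum_{i=1}^n\sum_{v\in C_i}x_v+n\,\omega(x)\ \ge0 .
\]
Call a stable set \emph{heavy} if it contains $\sigma_i$ for more than $(1-\mu)n/2$ indices $i$.

\begin{lemma}\label{lem:hard}
The function $F_\sigma$ is geodesically convex. Its minimum is $-\mu n$, attained at distance $\sqrt n$ from the origin. If every stable set has at most $q$ vertices in $W$, then $F_\sigma$ is $\sqrt{n+n^2q}$-Lipschitz. On the orthant of any stable set that is not heavy, $F_\sigma=F_0$.
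\end{lemma}
\begin{proof}
The $i$th summand in \eqref{eq:hard} is the maximum of
\[
 -\lambda+\sum_{v\in C_i}x_v+\omega(x)
 \qquad\text{and}\qquad
 \lambda-x_{\sigma_i}+\sum_{v\in C_i\setminus\{\sigma_i\}}x_v+\omega(x).
\]
All neighbors of $\sigma_i$ lie in $C_i\cup W$. So the second expression is $\lambda+h_{\sigma_i}(x)$ plus a sum of coordinates. By Lemma~\ref{lem:convex}, both are jointly convex in $(x,\lambda)$. Minimizing over $\lambda$ preserves convexity.

The summands are nonnegative. They all vanish when $\lambda=1$ and $x$ is the indicator vector of $\{\sigma_1,\dots,\sigma_n\}$. This gives the minimum.

An orthant has at most one coordinate in each clique. On it, for fixed $\lambda$, at most $n$ coordinates have slope $\pm1$ and at most $q$ have slope $n$. This proves the Lipschitz bound on each orthant, and hence in the length metric.

Finally, let the stable set contain $\sigma_i$ for $a$ indices $i$. For these indices $|x_{\sigma_i}-\lambda|\ge x_{\sigma_i}-\lambda$. For the others $x_{\sigma_i}=0$ and $|x_{\sigma_i}-\lambda|=\lambda$. The expression in braces is therefore at least $F_0(x)+\lambda(n-2a-\mu n)$. If $a\le(1-\mu)n/2$, its minimum is at $\lambda=0$.
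\end{proof}

\subsection{Queries and the final output}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Choose $\sigma$ uniformly. A fixed stable set meets each clique at most once, so it is heavy with probability at most
\[
 p=\Pr\bigl[\mathrm{Bin}(n,1/k)>(1-\mu)n/2\bigr].
\]
Fix the random bits of an algorithm that makes at most $Q$ queries, and run it on $F_0$. Its queries and the support of its output form at most $Q+1$ stable sets, all independent of $\sigma$. If none is heavy, the run on $F_\sigma$ is identical, and the output has objective gap at least $\mu n$. Hence, when $\mu n>\eps LR$, the success probability is at most $(Q+1)p$. Success with probability $1/2$ requires $Q\ge1/(2p)-1$.

In $S_k^n$ the set $W$ is empty, and we take $L=R=\sqrt n$. For $\eps<\mu<1-2/k$, the Chernoff bound gives $p\le\exp\bigl(-n\,\mathrm{KL}(\frac{1-\mu}2\Vert\frac1k)\bigr)$. Letting $\mu\downarrow\eps$ proves the first claim.

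In $\mathcal T_{3n+1}$, divide $3n$ leaves into $n$ triples. Let $C_i$ consist of the three splits that cut off two leaves of the $i$th triple. These are pairwise incompatible, while splits from different triples are compatible. Here $q\le3n-2$, so we take $L=\sqrt3\,n^{3/2}$ and $R=\sqrt n$. With $\mu=1/6$ we have $\mu n>LR/(11n)$. Hoeffding's inequality gives $p\le e^{-2n(5/12-1/3)^2}=e^{-n/72}$.
\end{proof}

\subsection{Restriction to lattice points}

Identify $\{0,\dots,k\}^n$ with the points of $S_k^n$ whose coordinates are $0$ or $1$, and take $\mu=1/n$. Then \eqref{eq:hard} becomes
\[
 g_\sigma(x)=|\supp x|+\phi(a(x)),\qquad
 a(x)=|\{i:x_i=\sigma_i\}|,\qquad
 \phi(a)=\min\{0,\,n-1-2a\}.
\]

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:ksub}]
We first verify that $g_\sigma$ is $k$-submodular. Let $x$ and $y$ have distinct nonzero entries in $c$ coordinates, and let $\sigma_i$ be one of the two entries in $c'\le c$ of them. Counting coordinate by coordinate,
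\begin{align*}
 |\supp x|+|\supp y|&=|\supp(x\sqcap y)|+|\supp(x\sqcup y)|+2c,\\
 a(x)+a(y)&=a(x\sqcap y)+a(x\sqcup y)+c'.
\end{align*}
Also $a(x\sqcap y)\le\min\{a(x),a(y)\}$. Since $\phi$ is concave and $2$-Lipschitz,
\[
 \phi(a(x))+\phi(a(y))\ge\phi(a(x\sqcap y))+\phi\bigl(a(x\sqcup y)+c'\bigr)
 \ge\phi(a(x\sqcap y))+\phi(a(x\sqcup y))-2c'.
\]
Adding the identity for supports proves $k$-submodularity.

We have $g_\sigma(\sigma)=-1$ and $g_\sigma\ge0$ elsewhere. Moreover $g_\sigma(x)=|\supp x|$ unless $a(x)\ge n/2$. For fixed $x$ and uniform $\sigma$,
\[
 \Pr[a(x)\ge n/2]\le(k-1)^{-n/2}\,\mathbb E\,(k-1)^{a(x)}\le\Bigl(\frac{2\sqrt{k-1}}k\Bigr)^n.
\]
The preceding argument, with $|\supp x|$ as the public function, completes the proof.
\end{proof}

\section{Convexifying the Mean}\label{sec:mean}

\subsection{A retraction from the double cover}

The bipartite double cover $\widetilde G$ has vertex set $V\times\{1,2\}$, with $(u,1)$ adjacent to $(v,2)$ whenever $uv\in E$. Its orthant space is
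\[
 \widetilde\OO=\{(x,x')\in\RR_+^V\times\RR_+^V:\ x_ux'_v=0\text{ for all }uv\in E\text{, in both orders}\}.
\]
It contains $(x,0)$ and $(0,x)$ for every $x\in\RR_+^V$. It contains $(y,y)$ exactly when $y\in\OO(G)$. The constraints in \eqref{eq:Gamma} for $\widetilde G$ split into two groups with no common variable. By \eqref{eq:distance}, the metric of $\widetilde\OO$ therefore satisfies
\begin{equation}\label{eq:double}
 \widetilde d\bigl((x,x'),(t,t')\bigr)^2=\norm{x-t}^2+\norm{x'-t'}^2+\Gamma(x,t')+\Gamma(x',t).
\end{equation}

\begin{proposition}[Repairing an infeasible point]\label{prop:retract}
For every $x\in\RR_+^V$ there is $\rho(x)\in\OO(G)$ such that
\[
 d(\rho(x),t)^2\le\norm{x-t}^2+\Gamma(x,t)-\tfrac12\Gamma(x,x)\qquad\text{for all }t\in\OO(G).
\]
\end{proposition}
\begin{proof}
Swapping the two components is an isometry of $\widetilde\OO$ that exchanges $A=(2x,0)$ and $B=(0,2x)$. It fixes their unique midpoint. This midpoint thus has the form $(y,y)$ with $y\in\OO(G)$, and we set $\rho(x)=y$.

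Let $Z=(t,t)$. By \eqref{eq:double} and the homogeneity of $\Gamma$,
\begin{align*}
 \widetilde d((y,y),Z)^2&=2\,d(y,t)^2,\\
 \widetilde d(A,Z)^2=\widetilde d(B,Z)^2&=\norm{2x-t}^2+\norm t^2+2\Gamma(x,t),\\
 \widetilde d(A,B)^2&=8\norm x^2+4\Gamma(x,x).
\end{align*}
Inequality \eqref{eq:cat} with $\lambda=1/2$ gives
\begin{align*}
 2\,d(y,t)^2&\le\norm{2x-t}^2+\norm t^2-2\norm x^2+2\Gamma(x,t)-\Gamma(x,x)\\
 &=2\norm{x-t}^2+2\Gamma(x,t)-\Gamma(x,x).\qedhere
\end{align*}
\end{proof}

\subsection{Orthant spaces and tree space}

\begin{theorem}[Exact convexification]\label{thm:convexify}
For $t^1,\dots,t^m\in\OO(G)$,
\begin{equation}\label{eq:program}
 \boxed{\quad\mean_w(t^1,\dots,t^m)=\argmin_{x\in\RR_+^V}\ \sum_{i=1}^mw_i\Bigl(\norm{x-t^i}^2+\Gamma(x,t^i)\Bigr).\quad}
\end{equation}
\end{theorem}
\begin{proof}
Call the objective $F$. It is continuous and strongly convex by Lemma~\ref{lem:Gamma}, so it has a unique minimizer $x^*$. On $\OO(G)$ it equals the Fr\'echet function, by \eqref{eq:distance}. Proposition~\ref{prop:retract} gives $F(\rho(x^*))\le F(x^*)$. Hence $x^*=\rho(x^*)\in\OO(G)$, and $x^*$ is the mean.
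\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}(1) for orthant spaces and tree space]
Let $b$ be the largest coordinate of any data point. The set $\OO(G)\cap[0,b]^V$ is closed and convex and contains the data, so it contains the mean $x^*$. By \eqref{eq:double},
\[
 \Gamma(x,t)=\widetilde d\bigl((x,0),(0,t)\bigr)^2-\norm x^2-\norm t^2 .
\]
Lemma~\ref{lem:compute} therefore evaluates $F$ to any precision in polynomial time. On $[0,b]^V$ the Lipschitz constant of $F$ is $O(b\sqrt{|V|})$. Fact~\ref{fact:ellipsoid} yields $x$ in this box with $F(x)\le F(x^*)+\eta^2$. Strong convexity gives $\norm{x-x^*}\le\eta$.

Replace by zero every coordinate of $x$ that is at most $\eta$. The resulting $\widehat x$ has support contained in $\supp x^*$. So $\widehat x\in\OO(G)$, and $\widehat x$ shares an orthant with $x^*$. Thus $d(\widehat x,x^*)=\norm{\widehat x-x^*}\le2\eta\sqrt{|V|}$. Take $\eta=\eps/(2|V|)$.

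In tree space, the trees using only splits that occur in the data form a closed convex set. Projection onto it does not increase any distance to a data point. For both parts of the theorem we may therefore restrict $V$ to these splits, whose number is at most the input size.
\end{proof}

\subsection{General cube complexes}

Let $X\subset[0,1]^N$ be a CAT(0) cube complex. Its diameter is at most $N$. Put $\lambda=1/(8N)$ and
\[
 \Psi(y)=\mean_w\bigl(y\#_\lambda t^1,\dots,y\#_\lambda t^m\bigr).
\]

\begin{lemma}\label{lem:fixed}
The map $\Psi$ is $(1-\lambda)$-Lipschitz and fixes $y^*=\mean_w(t^1,\dots,t^m)$.
\end{lemma}
\begin{proof}
Convexity of the metric gives $d(y\#_\lambda t,y'\#_\lambda t)\le(1-\lambda)d(y,y')$. The first claim follows from \eqref{eq:contract}.

Put $p^i=y^*\#_\lambda t^i$. For any $z$, the triangle inequality and Cauchy--Schwarz give
\[
 d(z,t^i)^2\le\bigl(d(z,p^i)+(1-\lambda)d(y^*,t^i)\bigr)^2\le\lambda^{-1}d(z,p^i)^2+(1-\lambda)d(y^*,t^i)^2 .
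\]
Average over $i$ and use the minimality of $y^*$. This yields
\[
 \sum_iw_id(z,p^i)^2\ge\lambda^2\sum_iw_id(y^*,t^i)^2=\sum_iw_id(y^*,p^i)^2 ,
\]
so $y^*$ is also the mean of the $p^i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}(1) for cube complexes]
Fix $\eta\le1/8$. We show how to evaluate $\Psi(y)$ within distance $2\eta$. By Lemma~\ref{lem:compute}, compute points $p^i$ within $\eta$ of $y\#_\lambda t^i$. Each is within $1/4$ of $y$.

Let $o$ be obtained by rounding each coordinate of $y$ to a nearest integer. A literal that vanishes at $y$ also vanishes at $o$, so $o\in X$. All $p^i$ lie in the closed convex set
\[
 Y=\{x\in X:\ |x_e-o_e|\le3/4\text{ for all }e\}.
\]
Use the coordinates $u_e=|x_e-o_e|$ on $Y$. A literal equal to $1$ at $o$ is positive throughout $Y$, and a literal equal to $0$ at $o$ is some $u_e$. Each conflict therefore either forces one coordinate to vanish or reads $u_eu_f=0$. So $Y$ is the intersection of an explicit orthant space with the box $u\le3/4$. It is convex in both ambient spaces, and both induce on it the same length metric. The mean of the $p^i$ lies in $Y$ and is the same in both spaces.

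Compute this mean within $\eta/2$ by the algorithm for orthant spaces. Then round its $u$-coordinates down to multiples of $\eta/(2N)$. The result lies in $Y$, has bit size $O(N\log(N/\eta))$, and is within $2\eta$ of $\Psi(y)$ by \eqref{eq:contract}.

Iterate from $y_0=t^1$. By Lemma~\ref{lem:fixed},
\[
 d(y_j,y^*)\le(1-\lambda)^jN+2\eta/\lambda .
\]
For $\eps\le1$, take $\eta=\lambda\eps/4$ and $j=\lceil8N\log(2N/\eps)\rceil$.
\end{proof}

\subsection{Medians, circumcenters and other objectives}

\begin{proof}[Proof of Theorem~\ref{thm:mean}(2)]
By projection we may restrict to a compact convex set $Y$ that contains the data and has a known diameter bound $D$. Take $Y=X$ for a cube complex and $Y=\OO(G)\cap[0,b]^V$ for an orthant space. For $r\in\RR_+^m$, define
\[
 \psi(r)=\min_{y\in Y}\max_i\bigl(d(y,t^i)^2-r_i^2\bigr),\qquad
 \varphi(r)=\min_{y\in Y}\max_i\bigl(d(y,t^i)-r_i\bigr)_+ .
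\]

\emph{Computing $\psi$.} The set of vectors dominating $(d(y,t^i)^2-r_i^2)_i$ for some $y\in Y$ is convex, because squared distances are geodesically convex. Separating it from $\{v:\max_iv_i<\psi(r)\}$ gives
\[
 \psi(r)=\max_wH(w),\qquad H(w)=\min_{y\in Y}\sum_iw_i\bigl(d(y,t^i)^2-r_i^2\bigr),
\]
where $w$ ranges over the simplex. The function $H$ is concave and Lipschitz. It is evaluated by part~(1) and Lemma~\ref{lem:compute}. Fact~\ref{fact:ellipsoid} thus approximates $\psi(r)$ and finds $w$ with $H(w)\ge\psi(r)-\eta^2$.

Let $y_r$ attain $\psi(r)$ and let $y_w=\mean_w(t^1,\dots,t^m)$. By \eqref{eq:variance}, $\psi(r)\ge H(w)+d(y_r,y_w)^2$. So $d(y_r,y_w)\le\eta$, and we can approximate $y_r$ as well.

\emph{Computing $\varphi$.} Let $c\ge0$. If $\psi(r+c\mathbf1)>0$, then $\varphi(r)>c$. If $\psi(r+c\mathbf1)\le\eta^2$, then $\varphi(r)\le c+\eta$. An estimate of $\psi$ within $\eta^2/2$ certifies one of these alternatives. Bisection on $[0,D]$ therefore finds $c$ with $\varphi(r)\le c\le\varphi(r)+2\eta$.

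\emph{The outer problem.} The function $\varphi$ is convex, as a partial minimum of a jointly convex function. It is $1$-Lipschitz in the maximum norm. We have
\[
 \min_{y\in Y}\Phi\bigl(d(y,t^1),\dots,d(y,t^m)\bigr)=\min_{r\in[0,D]^m}\bigl\{\Phi(r)+\Lambda\varphi(r)\bigr\}.
\]
Indeed, the distance vector $r$ of any $y\in Y$ has $\varphi(r)=0$. Conversely, a point attaining $\varphi(r)$ has distance vector at most $r+\varphi(r)\mathbf1$.

Solve the right side up to $\eta$ by Fact~\ref{fact:ellipsoid}. For the resulting $r$, find $c$ as above. Then $\psi(r+c\mathbf1)\le0$, so the point attaining it is within distance $r_i+c$ of each $t^i$. Return an approximation of this point within $2\eta$. Its objective value exceeds the minimum by at most $(1+4\Lambda)\eta$. The subroutines are nested to constant depth, so the total time is polynomial.
\end{proof}

\section{Matching Upper Bound}\label{sec:upper}

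We prove the upper bound in Theorem~\ref{thm:ksub}, which matches the base of the lower bound up to a factor of four. Write $\Delta_{j,a}g(x)$ for the change in $g$ when a zero coordinate $j$ of $x$ is set to $a\ne0$. The definition of $k$-submodularity gives two inequalities. First, $\Delta_{j,a}g(x)+\Delta_{j,a'}g(x)\ge0$ for $a\ne a'$. Second, $\Delta_{j,a}g(x)$ does not increase when other zero coordinates of $x$ are filled in.

\begin{lemma}[One orthant gives a cut]\label{lem:cut}
Given $y\in\{1,\dots,k\}^n$, polynomially many queries yield a point with value $\nu$ and a vector $b^+\ge0$ such that
\[
 g(z)\ge\nu+\sum_{j:\,z_j=y_j}b_j^+-\sum_{j:\,z_j\ne y_j}b_j^+\qquad\text{for all }z\in\{1,\dots,k\}^n .
\]
\end{lemma}
\begin{proof}
Let $y_A$ agree with $y$ on $A$ and vanish elsewhere. The set function $A\mapsto g(y_A)-g(0)$ is submodular. An ordering of the coordinates, say $1,\dots,n$, defines its greedy vector
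\[
 b_j=g(y_{\{1,\dots,j\}})-g(y_{\{1,\dots,j-1\}}).
\]
Change $z$ into $y$ one coordinate at a time in this order. When $z_j\ne y_j$, let $x$ be the current point with coordinate $j$ set to zero. This step changes $g$ by
\[
 \Delta_{j,y_j}g(x)-\Delta_{j,z_j}g(x)\le2\Delta_{j,y_j}g(x)\le2b_j .
\]
Put $\chi_j=1$ if $z_j=y_j$ and $\chi_j=-1$ otherwise. Summing the steps and using $g(y)=g(0)+\sum_jb_j$ gives
\[
 g(z)\ge g(0)+\sum_j\chi_jb_j .
\]
This inequality also holds for convex combinations of greedy vectors.

Schrijver's algorithm~\cite{Sch00} finds $\nu=\min_Ag(y_A)$ together with such a combination $b$ satisfying $\sum_j\min(b_j,0)=\nu-g(0)$. Take $b_j^+=\max(b_j,0)$ and use $\chi_j\min(b_j,0)\ge\min(b_j,0)$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:ksub}]
Treat each of the $2^n$ supports $U$ separately, fixing the other coordinates at zero. Split $U$ into sets $I$ and $J$ of size at most $\lceil n/2\rceil$. Maintain a candidate set $\mathcal C$, initially $\{1,\dots,k\}^U$.

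Let $y$ combine a most frequent pattern of $\mathcal C$ on $I$ with a most frequent pattern on $J$, and apply Lemma~\ref{lem:cut}. If $\sum_Ib_j^+\ge\sum_Jb_j^+$, delete all candidates that agree with $y$ on $I$. Otherwise delete those that agree with $y$ on $J$. Every deleted candidate has value at least $\nu$, which is the value of a point already found.

Each round deletes at least a fraction $k^{-\lceil n/2\rceil}$ of $\mathcal C$. So $\mathcal C$ is empty after at most $1+k^{\lceil n/2\rceil}n\log k$ rounds. The best point found over all supports is a minimizer.
\end{proof}

\section{Discussion}\label{sec:scope}

Bounded negative curvature multiplies the query complexity of convex optimization by a polynomial factor. Branching can make it exponential in the dimension, and three rays per factor suffice. Means remain tractable because squared distances extend convexly to a Euclidean space of polynomial dimension, and a single retraction removes all incompatibilities without increasing any of them. Theorem~\ref{thm:lower} shows that no algorithm using only orthant queries achieves this for general convex functions.

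The lower bound depends on the oracle. It covers values and all information available within one cell. It does not cover an oracle that searches the exponentially many cells around a singular point, for instance one that returns a steepest descent direction at the origin. For $k$-submodular functions we have not determined the exact base of the exponential.

The algorithm for means is polynomial in the bit model, and we have not optimized its exponent. It identifies every split of the mean whose length exceeds the requested accuracy. It does not decide whether a shorter split has length exactly zero.

Finally, our lower bounds use singular points essentially. They do not show whether the rate $\Theta(\zeta\eps^{-2})$ of~\cite{Wu26,C26} holds on every high-dimensional Hadamard manifold of pinched negative curvature.

\end{document}
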